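\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\QQ}{\mathbb{Q}}\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}\newcommand{\cO}{\mathcal{O}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\fS}{\mathfrak{S}}\newcommand{\fF}{\mathfrak{F}}\newcommand{\LL}{\Lambda}
\newcommand{\Tb}{\overline{T}}\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Char}{char}\DeclareMathOperator{\len}{len}\DeclareMathOperator{\ind}{ind}
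\DeclareMathOperator{\res}{res}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\tor}{\mathrm{tor}}

\begin{document}
\title{Signed anticyclotomic main conjectures for weight two newforms at inert non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a weight two newform on $\Gamma_0(N)$, $p\ge5$ a good non-ordinary prime, and $K$ an imaginary quadratic field in which $p$ is inert. For elliptic curves, Burungale, B\"uy\"ukboduk and Lei formulated plus/minus Heegner point main conjectures, and proved the minus conjecture for semistable curves under a ramification hypothesis. We extend their work in two ways:
\begin{itemize}
\item[1.] We construct signed local conditions for arbitrary $a_p(f)$.
\item[2.] We prove both signed main conjectures integrally, for either root number, without assuming semistability, large residual image or residual ramification.
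\end{itemize}
For elliptic curves this settles the minus conjecture in full and determines the factor missing from the plus conjecture.

The proof combines level raising modulo high powers of $p$, the Gross--Zagier formula over two imaginary quadratic fields, and an Eisenstein congruence divisibility of Fouquet and Wan.
\end{abstract}
\maketitle

\section{Introduction}

The anticyclotomic main conjectures describe the Selmer group of a modular form over the anticyclotomic $\ZZ_p$-extension of an imaginary quadratic field $K$ in terms of CM points. This article proves them for newforms of weight two at primes which are non-ordinary and inert in $K$.

Let $f\in S_2(\Gamma_0(N))$ be a newform and $p\ge5$ a prime not dividing $N$. Let $\cO$ be the ring of integers of a finite extension of $\QQ_p$ containing the Hecke eigenvalues, with uniformizer $\varpi$, and suppose that $a_p(f)\in\varpi\cO$. Suppose that $p$ is inert in $K$ and that the discriminant $D_K$ is prime to $N$. Factor $N=N^+N^-$ into its split and inert parts. Our only further assumption is:
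\begin{itemize}
\item[(\textbf{H})] $N^-$ is square-free.
\end{itemize}
We call $(f,K)$ \emph{indefinite} if $N^-$ has an even number of prime factors, and \emph{definite} otherwise. Let $K_\infty/K$ be the anticyclotomic $\ZZ_p$-extension, $\Gamma$ its Galois group, and $\LL=\cO[[\Gamma]]$. Fix generators $\gamma$ of $\Gamma$ and $\gamma_0$ of the inertia subgroup $\Gamma_0$ at $p$. If $p\nmid h_K$, then $\Gamma_0=\Gamma$.

At ordinary primes the indefinite conjecture is due to Perrin-Riou. Howard \cite{How} recast the method of Bertolini and Darmon \cite{BD} as a criterion for it, and the criterion was verified under some hypotheses in \cite{BCK}, using Zhang's work \cite{Zh}. Signed versions at split supersingular primes were studied in \cite{DI,CW}. The inert case became accessible when Burungale, Kobayashi and Ota \cite{BKO} proved Rubin's conjecture on local units. It was then taken up for elliptic curves in \cite{BBL1,BBL2,BLV}.

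\subsection{Main results}
For $\bullet\in\{\flat,\sharp\}$ we define a local condition at $p$ in \S\ref{s:local}. It gives a compact Selmer group $\fS^\bullet$ and a discrete Selmer group over $K_\infty$ with Pontryagin dual $\cX^\bullet$. CM points give a class $\kappa^\bullet\in\fS^\bullet$ in the indefinite case and an element $\theta^\bullet\in\LL$ in the definite case.

\subsubsection{Main conjectures}
Suppose that $f$ corresponds to an elliptic curve and that $(f,K)$ is indefinite. Then our $\flat$ and $\sharp$ conditions are the minus and plus conditions, and the signed Heegner classes of \cite{BBL2} are
\begin{equation}\label{e:pm}
\kappa^-=\kappa^\flat,\qquad \kappa^+=(\gamma_0-1)\kappa^\sharp .
\end{equation}
(If $p\mid h_K$, we number the layers of $K_\infty$ from the last unramified one.) Conjecture 1.1 of \cite{BBL2} predicts that $\cX^\pm$ has rank one and that $\Char(\fS^\pm/\LL\kappa^\pm)^2=\Char(\cX^\pm_\tor)$, in $\LL$ for the minus sign and in $\LL[1/p]$ for the plus sign.

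The main theorem of \cite{BBL2} gives the ranks, the minus equality and one plus divisibility. It assumes that the curve is semistable, and that the residual representation is ramified at each $\ell\mid N^+$ and at each $\ell\mid N^-$ with $\ell^2\equiv1\bmod p$. The case $a_p(f)\ne0$ is left open there for want of local points.

\subsubsection{Results}
\begin{theorem}\label{t:main}
Let $f$, $p$ and $K$ be as above, assume \textup{(\textbf{H})}, and let $\bullet\in\{\flat,\sharp\}$.
\begin{itemize}
\item[i)] If $(f,K)$ is indefinite, then $\fS^\bullet$ and $\cX^\bullet$ have $\LL$-rank one and
\[\Char_\LL(\fS^\bullet/\LL\kappa^\bullet)^2=\Char_\LL(\cX^\bullet_\tor).\]
\item[ii)] If $(f,K)$ is definite, then $\cX^\bullet$ is $\LL$-torsion and $(\theta^\bullet)^2=\Char_\LL(\cX^\bullet)$.
\end{itemize}
These are equalities of ideals of $\LL$, and both sides have $\mu$-invariant zero.
\end{theorem}

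The form may have complex multiplication, and $p$ may divide its Tamagawa numbers or $h_K$. With \eqref{e:pm} we obtain the following.

\begin{corollary}
Let $E/\QQ$ be an elliptic curve with good supersingular reduction at $p\ge5$, and let $K$ be as above with $(E,K)$ indefinite. Then the rank assertions and the minus equality of \cite[Conjecture 1.1]{BBL2} hold. For the plus sign,
\[\Char_\LL(\fS^+/\LL\kappa^+)^2=(\gamma_0-1)^2\,\Char_\LL(\cX^+_\tor).\]
\end{corollary}

\begin{corollary}\label{c:conv}
Suppose that $(f,K)$ is indefinite and that the $\varpi^\infty$-Selmer group of $f$ over $K$ has corank one. Let $\Sh$ be its quotient by its divisible part. Then $L'(f/K,1)\neq0$, and the Heegner point is divisible exactly by $\varpi^i$, where
$2i=\len_\cO\Sh+2\sum_{\ell\mid N^+}t_\ell$
and $t_\ell$ is the Tamagawa exponent at $\ell$.
\end{corollary}

\begin{remark}
The equalities use one result which, to our knowledge, is available only as a preprint: the divisibility of Fouquet and Wan recalled as Theorem \ref{t:FW}. It enters only in \S\ref{s:split}. The rank assertions, the vanishing of $\mu$ and the inclusions $\subset$ do not depend on it (Theorem \ref{t:div}). We do not treat $p=3$, nor primes ramified in $K$.
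\end{remark}

\subsection{Strategy}
The proof in \cite{BBL2} shows that a bipartite Euler system is non-zero modulo the maximal ideal of $\LL$. This fails when $p$ divides a Tamagawa number at a prime of $N^+$. We study instead the quotient $\delta_f$ of the two sides of the main conjecture.

We first show that $\delta_f$ lies in $\LL$ and is non-zero modulo $\varpi$. The same argument over the discrete valuation ring $\LL/\varpi$ shows that its $\lambda$-invariant is unchanged by sufficiently deep level raising. We may therefore replace $f$ by a newform $g$ with very small Selmer groups.

Next we use a second imaginary quadratic field $K'$, in which $p$ splits. The $L$-function of $g$ over $KK'$ factors over $K$ and also over $K'$. By the Gross--Zagier formula, the indices of two Heegner points attached to $K$ have the same sum as those of two Heegner points attached to $K'$. Eisenstein congruences bound the second sum from above, and this forces $\delta_g$ to be a unit.

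Locally, the main difficulty for $a_p(f)\neq0$ is the self-duality of the signed conditions. We deduce it from a functional equation (Lemma \ref{l:iso}).

\subsection{Related works}
Bertolini, Longo and Venerucci \cite{BLV} prove the definite and indefinite minus conjectures, and one plus divisibility, for elliptic curves with surjective residual representation. They assume $p\nmid h_K$ and impose local conditions at the primes dividing $N$. Lei and Zhao \cite{LZ} show under mild hypotheses that the uncorrected plus equality fails. At inert non-ordinary primes these papers treat only elliptic curves.

Several of our arguments adapt earlier ideas. The $\sharp/\flat$ decomposition is Sprung's \cite{Sp}, and the construction of local points from quasi-canonical liftings comes from \cite{BKO}. Sweeting \cite{Sw} built bipartite Euler systems without multiplicity one, allowing primes $q\equiv-1\bmod p$, and lifted deep congruences to characteristic zero following \cite{Ra,FKP}. Proposition \ref{p:lift} is a variant of her lifting result which includes CM forms. The comparison of Iwasawa invariants follows \cite{GV,PW}, and descent formulas related to Proposition \ref{p:control} appear in \cite{JSW,CS,LZ}. The use of Eisenstein congruences over $K'$ follows \cite{JSW}, and the passage to a biquadratic field is in the spirit of \cite{BCS}.

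\subsection{Organization}
Sections \ref{s:not}--\ref{s:sel} contain the notation, the local theory and a control theorem. Section \ref{s:shim} treats CM points and level raising. Section \ref{s:bip} proves one divisibility and the invariance of $\lambda(\delta_f)$. Section \ref{s:split} completes the proof.

\section{Notation}\label{s:not}

Enlarging $\cO$ affects none of our statements. Put $\FF=\cO/\varpi$ and $a=a_p(f)$. Let $A$ be an abelian variety attached to $f$ on which the maximal order of the Hecke field acts. Completed tensor products with $\cO$ over this order are written $\otimes\cO$. Put
\[T=T_\infty=T_pA\otimes\cO,\qquad T_n=T/\varpi^n,\qquad \Tb=T_1,\qquad W=T\otimes\QQ_p/\ZZ_p.\]
Let $G$ be the formal group of $A$ over $\ZZ_p$ with scalars extended to $\cO$. Its Lie algebra is free of rank one over $\cO$, and $G(k)=A(k)\otimes\cO$ for $k/\QQ_p$ finite. Fix a complex conjugation $\tau$.

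Inertia at $p$ acts on $\Tb$ by the two fundamental characters of level two \cite[Theorem 2.6]{Ed}. This has two consequences.
\begin{itemize}
\item[(T1)] The representation $\Tb|_{G_{\QQ_p}}$ is absolutely irreducible, and is independent of $f$ because its determinant is cyclotomic. It has no invariants over extensions of tame ramification index less than $p^2-1$.
\item[(T2)] Some element $\zeta$ of the inertia group at $p$ acts on $T$ as a scalar of order $p-1$.
\end{itemize}

By Dirichlet's theorem, choose a prime $\ell_0\nmid 6ND_K$ with $-\ell_0\equiv1\bmod4$ and $-\ell_0\equiv4\bmod p$ such that, in
\[K'=\QQ(\sqrt{-\ell_0}),\]
the primes dividing $N^-$ are inert and the other primes dividing $2ND_K$ split. Then $p$ splits in $K'$ and $\ell_0\not\equiv-1\bmod p$. By quadratic reciprocity $\ell_0$ is inert in $K$. Let $\eta,\eta'$ be the quadratic characters of $K,K'$. A \emph{datum} is one of the pairs
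\[(L,\chi)=(K,1),\quad(K,\eta'),\quad(K',1),\quad(K',\eta).\]
We write $c$ for the conductor of $\chi$, and also view $\chi$ as a ring class character of $L$ of conductor $c$. Theorem \ref{t:main} concerns $(K,1)$. Keeping $K'$ fixed, we will also apply our results to newforms of level $NS$, where $S$ is a product of distinct primes inert in both fields.

Given a datum, $\Gamma$ and $\LL$ refer to the anticyclotomic extension $L_\infty/L$. Put $\TT=T\otimes\chi\otimes\LL$, normalized so that $H^1(L,\TT)$ is the Iwasawa cohomology of $T\otimes\chi$. Write $L_\ell=L\otimes\QQ_\ell$. The induction of $\TT$ to $\QQ$ is symplectically self-dual. So the Tate pairings on $H^1(L_\ell,\TT\otimes_\LL R)$ are symmetric and $R$-bilinear for quotients $R$ of $\LL$. A submodule is \emph{Lagrangian} if it is its own annihilator.

By (T1), the functors $M\mapsto H^1(L,\TT\otimes_\LL M)$ and $M\mapsto H^1(L_p,\TT\otimes_\LL M)$ are left exact. The module $\cH=H^1(L_p,\TT)$ is free of rank four, its pairing is perfect, and it commutes with base change.

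\section{Local points and signed conditions}\label{s:local}

In this section $L=K$. Let $K_m$ be the fixed field of $\Gamma_0^{p^m}$. The prime $p$ splits completely in $K_0/K$. Put $Y=\gamma_0-1$, $\omega_m=\gamma_0^{p^m}-1$ and $\Phi_m=\omega_m/\omega_{m-1}$ for $m\ge0$, where $\omega_{-1}=\omega_0$, so that $\Phi_0=1$.

\subsection{Signed decomposition}
Let $1\le n\le\infty$. A \emph{system modulo $\varpi^n$} is a sequence $(x_m)_{m\ge-1}$ such that
\begin{equation}\label{e:sys}
(p+1)x_0=ax_{-1},\qquad x_{m+1}\equiv ax_m-\Phi_mx_{m-1}\bmod\omega_m\quad(m\ge0).
\end{equation}
Here $x_m$ lies in $\LL/(\varpi^n,\omega_m)$, or in the global or $p$-local $H^1$ of $\TT/(\varpi^n,\omega_m)$. On cohomology, reduction modulo $\omega_m$ is corestriction to $K_m$, and multiplication by $\Phi_m$ is restriction. For $n=\infty$ we simply say \emph{system}.

\begin{lemma}\label{l:dec}
For $x^\flat,x^\sharp$ in $\LL/\varpi^n$, or in $H^1$ of $\TT/\varpi^n$, put
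\[\tilde x_{-1}=x^\flat,\qquad \tilde x_0=\tfrac{a}{p+1}x^\flat+Yx^\sharp,\qquad \tilde x_{m+1}=a\tilde x_m-\Phi_m\tilde x_{m-1}.\]
Then $(x^\flat,x^\sharp)\mapsto(\tilde x_m\bmod\omega_m)_m$ is a bijection onto the set of systems modulo $\varpi^n$.
\end{lemma}
\begin{proof}
Put $\nu_{-1}=1$, $\nu_0=Y$ and $\nu_{m+1}=-\Phi_m\nu_{m-1}$. In $\LL/\varpi$ we have $a=0$. By induction, a system then has $x_m=\nu_mz_m$, where $z_m$ is unique modulo $\omega_m/\nu_m$ and $z_{m+2}$ lifts $z_m$. The limits over odd and even $m$ are $x^\flat$ and $x^\sharp$.

The formation of systems is left exact in the coefficients, so the case of $\LL/\varpi^n$ follows by induction on $n$ and passage to the limit. Truncated systems form the kernel of a map of $\LL$-modules. The cohomological cases follow, since $H^1$ is left exact and commutes with inverse limits.
\end{proof}

If $a=0$, then $x_m=\nu_mx^\flat$ for odd $m$ and $x_m=\nu_mx^\sharp$ for even $m$. This gives \eqref{e:pm}.

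\subsection{Isotropy}
The character $\chi$ is trivial over $k=K_p$. The semi-local objects at $p$ are induced from $\Gamma_0$, so in the rest of this section we may assume that $\Gamma=\Gamma_0$. Let $k_m$ be the completion of $K_m$ above $p$, with integers $\mathfrak o_m$ and maximal ideal $\mathfrak m_m$.

A local system is \emph{finite} if each $x_m$ lies in $G(k_m)/\varpi^n$, where $k_{-1}=k$. This subgroup is the flat cohomology over $\mathfrak o_m$ of the finite flat model of $T_n$ over $\ZZ_p$. By Raynaud's theorem \cite{Ray} it is functorial in the $G_{\QQ_p}$-module $T_n$.

\begin{lemma}\label{l:iso}
Let $x,y$ be finite systems modulo $\varpi^n$, with $n=1$ or $n=\infty$. Then $\langle x^\flat,y^\flat\rangle=\langle x^\sharp,y^\sharp\rangle=0$.
\end{lemma}
\begin{proof}
Write $\tilde x_m=A_m\tilde x_0-B_m\tilde x_{-1}$, where $A_m,B_m\in\LL$ are given by the recursion. Put
\[Q(U,V)=\langle U\tilde x_0-V\tilde x_{-1},\,U\tilde y_0-V\tilde y_{-1}\rangle=c_1U^2+c_2UV+c_3V^2 .\]
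The group $G(k_m)$ is isotropic and stable under $\Gal(k_m/\QQ_p)$. Hence
\begin{equation}\label{e:Q}
Q(A_m,B_m)\equiv0\bmod\Phi_m\quad\text{for all large }m.
\end{equation}
Suppose that $a=0$ in the coefficient ring. Then $(A_m,B_m)$ is $(0,-\nu_m)$ for odd $m$ and $(\nu_m/Y,0)$ for even $m$. In characteristic zero, $\nu_m$ is prime to $\Phi_m$. Modulo $\varpi$, we use $\deg\Phi_m-2\deg\nu_m\ge(p-3)p^{m-1}$. In both cases \eqref{e:Q} forces $c_1=c_3=0$, which is the assertion.

Now let $n=\infty$ and $a\ne0$. We show that \eqref{e:Q} has no solution $Q\ne0$. The solutions form a saturated submodule of $\LL^3$, and each has $c_1\equiv c_3\equiv0\bmod\varpi$. So a solution with $c_2=0$ is zero, and any two solutions are proportional. Suppose that $Q\neq0$, and put $r=c_1/c_2$ and $s=c_3/c_2$. These have positive $\mu$-invariant.

Let $*$ denote the substitution $\gamma_0\mapsto\gamma_0^p$. By induction, $A_{m+1}=aA_m^*-\Phi_1B_m^*$ and $B_{m+1}=A_m^*$. Therefore $Q^*(\Phi_1V,aV-U)$ is also a solution. With $h=-\Phi_1-2as^*$, proportionality gives
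\[s^*=hr,\qquad \frac{hs}{\Phi_1}=\Phi_1r^*+a\Bigl(1+\frac{as^*}{\Phi_1}\Bigr).\]
If $s=0$, then $r=0$ and $a=0$, which is excluded. The pair of Iwasawa invariants $(\mu,\lambda)$, ordered lexicographically, is a valuation on $\mathrm{Frac}(\LL)$. If $s$ has value $(\mu,\lambda)$, then $r$ has value $(\mu,p\lambda-p+1)$. The three terms of the second equation thus have values
\[(\mu,\lambda),\qquad(\mu,\,p^2\lambda-(p-1)^2),\qquad(\mathrm{ord}_\varpi a,\,0).\]
The least value must occur twice. As $\lambda\in\ZZ$, the second value equals neither of the others. So the first and third agree and $\lambda=0$. But then the second is strictly smaller, a contradiction.
\end{proof}

\subsection{Local points}
Let $\fF$ be the Lubin--Tate group over $\ZZ_{p^2}$ for the uniformizer $-p$, with its model over $\ZZ_p$. Let $\ZZ_p[[t]]$ be the deformation ring of its special fibre, with $\fF$ at $t_0=0$. Write $\breve\ZZ_p=W(\overline{\FF}_p)$ and let $\Fr$ be its Frobenius.

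Fix a chain of cyclic subgroups $C_s\subset\fF$ of order $p^s$. By Gross \cite{Gr}, for $s\ge1$ the deformation $\fF/C_s$ is given by a uniformizer $t_s$ of the local ring class field $k[s]$, which has degree $p+1$ over $k_{s-1}$. By Lubin--Tate theory, the Galois action on $t_s$ is the action of $\ZZ_{p^2}^\times$ on the deformation space, conjugated by $\Fr^s$. Choose $t$ so that the roots of unity act on it linearly, through $\mu_{p+1}$. Put $u=t^{p+1}$ and $u_m=t_{m+1}^{p+1}$. Then $u_{-1}=0$, and $u_m$ is a uniformizer of $k_m$ for $m\ge0$.

Call a finite system \emph{geometric} if there is $\psi\in G(\ZZ_{p^2}[[u]])$ with
\begin{equation}\label{e:geo}
x_m=\psi^{\Fr^{m+1}}(u_m)\qquad(m\ge-1).
\end{equation}
The geometric systems form a compact $\Gamma$-stable $\cO$-module, hence a $\LL$-module.

They arise as follows. Let $\varphi$ be a Hecke-equivariant parametrization of $A\otimes\cO$ by a modular or Shimura curve $X$ with good reduction at $p$. Let $P_0\in X(k)$ have $p$-divisible group $\fF$ (or $\fF^2$) over $\breve\ZZ_p$, and let $P_s$ be its quotient by $C_s$. The Hecke relation at $p$ shows that
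\[x_{-1}=(p+1)\varphi(P_0),\qquad x_m=\Tr_{k[m+1]/k_m}\varphi(P_{m+1})\]
is a finite system. The Serre--Tate theorem gives $\iota:\mathrm{Spf}\,\breve\ZZ_p[[t]]\to X$ with $P_s=\iota^{\Fr^s}(t_s)$. So \eqref{e:geo} holds for $\psi=\sum_{\xi\in\mu_{p+1}}\varphi\iota(\xi t)$. Since $x_m\in G(k_m)$, the series $\psi^{\Fr^2}-\psi$ has zeros of valuation $p^{-m}$ for every $m$, and so vanishes. Thus $x$ is geometric. In particular, the systems of Heegner classes in \S\ref{s:shim} are geometric at $p$.

\begin{lemma}\label{l:pts}
There are geometric systems $d^1,d^2$ such that $d^1_{-1},d^2_{-1}$ is an $\cO$-basis of $G(k)$.
\end{lemma}
\begin{proof}
Take $X=X_0(N)$ and $\varphi$ surjective on Tate modules. By \cite{Ray} it is surjective on Lie algebras. So the invariant differential of $G$ pulls back to a weight two form which is non-zero modulo $\varpi$. As $2<p-1$, this form is not divisible by the Hasse invariant, so it is non-zero at some supersingular point.

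That point has a model over $\FF_{p^2}$ with Frobenius $-p$. We obtain $\iota$ over $\ZZ_{p^2}$ such that the linear coefficient $b_1\in\cO\otimes\ZZ_{p^2}$ of $\varphi\iota$ is non-zero modulo $\varpi$. Every lifting over $\ZZ_{p^2}$ of the special fibre of $\fF$ is isomorphic to $\fF$. Indeed, its Hodge line is spanned by $Fe$ for some generator $e$ of the Dieudonn\'e module, and any two generators differ by an automorphism because $F^2=-p$.

So we may take $P_0=\iota(t)$ for any $t\in p\ZZ_{p^2}$, or its Frobenius conjugate. The span of the resulting $x_{-1}$ in $G(k)/\varpi\cong\FF\otimes\FF_{p^2}$ contains the ideal generated by $b_1$ and $b_1^{\Fr}$, which is the unit ideal.
\end{proof}

\begin{lemma}\label{l:geo}
Let $x$ be a geometric system.
\begin{itemize}
\item[i)] If $x_{-1}\notin\varpi G(k)$, then $x^\sharp\notin(\varpi,Y)\cH$.
\item[ii)] If $x^\flat\in\varpi\cH$, then $x^\sharp\in\varpi\cH$.
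\end{itemize}
\end{lemma}
\begin{proof}
i) Let $b$ be the linear coefficient of $\psi$. Then $x_0\equiv x_{-1}^{\Fr}+b^{\Fr}u_0\bmod p^2$, and $x_0\in\varpi G(k)$ by \eqref{e:sys}. So $b\not\equiv0\bmod\varpi$. The image of $x_2$ in $G(\mathfrak m_2)/G(\mathfrak m_2^2)$, on which $\Gamma$ acts trivially, is $b^{\Fr}u_2$. Hence $x_2\notin(\varpi,Y)G(k_2)$.

By Rubin's conjecture, proved in \cite{BKO}, the Iwasawa cohomology of $T_p\fF$ has a direct summand of $\ZZ_p[[\Gamma]]$-rank two whose elements are finite at every character of order $p^m$ with $m\ge2$ even. By (T1) it gives a direct summand $V\subset\cH/\varpi$ of rank two such that $(0,v)$ defines a finite system modulo $\varpi$ for each $v\in V$. By Lemma \ref{l:iso}, $V$ is Lagrangian and contains $x^\sharp\bmod\varpi$. If $x^\sharp\in(\varpi,Y)\cH$, then $x^\sharp\equiv Yv$ with $v\in V$. Then $x_2\equiv Y\nu_2v$ lies in $(\varpi,Y)G(k_2)$, a contradiction.

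ii) We have $\psi(u_m)\in\varpi G(k_m)$ for all odd $m$, and $\mathfrak o_m/p=\FF_{p^2}[u]/(u^{p^m})$. By compactness $\psi\bmod p$ lies in $\varpi G(\FF_{p^2}[[u]])$. So $x_m\in\varpi G(k_m)+G(p\mathfrak o_m)$ for \emph{every} $m$. The extension $k_{m+1}/k_m$ has ramification break $1+p+\dots+p^m$, whence $\Tr\mathfrak o_{m+1}=p\mathfrak o_m$. Taking logarithms gives $\Tr G(p\mathfrak o_{m+1})\subset pG(p\mathfrak o_m)$. Thus $x_{m-1}\equiv-\Tr x_{m+1}\equiv0$ in $G(k_m)/\varpi$. Restriction is injective by (T1), so $x\equiv0\bmod\varpi$.
\end{proof}

\subsection{The signed conditions}
Define $\cH^\bullet=\{x^\bullet: x\text{ a finite system}\}\subset\cH$.

\begin{theorem}\label{t:local}
Let $\bullet\in\{\flat,\sharp\}$.
\begin{itemize}
\item[i)] $\cH^\bullet$ is a Lagrangian direct summand, and $\cH^\flat/(\gamma-1)=G(k)$.
\item[ii)] $\cH^\bullet/\varpi$ consists of the $x^\bullet$ for finite systems $x$ modulo $\varpi$. In particular it depends only on $\Tb$.
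\item[iii)] Let $\mathfrak a\subset\LL$ be an open ideal. For large $n$, every finite system modulo $\varpi^n$ has $x^\bullet\in\cH^\bullet+\mathfrak a\cH$.
\item[iv)] If $x$ is geometric, then $x^\flat$ and $x^\sharp$ are divisible by the same powers of $\gamma-1$ in $\cH/\varpi$.
\end{itemize}
\end{theorem}
\begin{proof}
By Lemmas \ref{l:pts} and \ref{l:geo}(i), $d^{1,\bullet}$ and $d^{2,\bullet}$ are independent modulo $(\varpi,Y)$. So they span a direct summand of rank two. By Lemma \ref{l:iso} this summand is Lagrangian and contains every $x^\bullet$, both in $\cH$ and in $\cH/\varpi$. This proves (i) and (ii).

The sets of finite systems modulo $\varpi^n$ are compact, and their inverse limit is the set of finite systems. This gives (iii). For (iv), write $x^\flat=\alpha_1d^{1,\flat}+\alpha_2d^{2,\flat}$. Lemma \ref{l:geo}(ii) gives $x^\sharp\equiv\alpha_1d^{1,\sharp}+\alpha_2d^{2,\sharp}\bmod\varpi$.
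\end{proof}

If $a=0$, then $\cH^\flat$ consists of the classes which are finite at the characters of order $p^m$ with $m$ zero or odd, and $\cH^\sharp$ of those which are finite at the remaining characters of finite order. These are Rubin's submodules, that is, the minus and plus conditions.

\section{Selmer groups}\label{s:sel}

Fix a datum and a Lagrangian direct summand $\cH^\bullet\subset\cH$. For $L=K$ it is $\cH^\flat$ or $\cH^\sharp$. For $L=K'$ it is the summand belonging to one of the two primes above $p$. Put
\[\fS^\bullet=\{x\in H^1(L,\TT):\res_px\in\cH^\bullet\}.\]
Let $\cX^\bullet$ be the Pontryagin dual of the group of classes in $H^1(L,\TT^\vee(1))=H^1(L_\infty,W\otimes\chi)$ which annihilate $\cH^\bullet$ and are locally trivial away from $p$. We often omit $\bullet$. All local cohomology vanishes at the primes dividing $c$.

\subsection{Specializations}
Let $\ell\mid N^+$. Then $\chi$ is trivial at $\ell$, and $H^2(L_\ell,\TT)$ is dual to a finite sum of copies of the invariants of $W$ over the unramified $\ZZ_p$-extension of $\QQ_\ell$. So it is finitely generated over $\cO$.

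A \emph{specialization} is a ring $R=\LL/(h)$, with $h=\varpi$ or $h=\gamma-1-x$ for some $x\in\varpi\cO$, such that $H^2(L_\ell,\TT)/h$ is finite for all $\ell\mid N^+$. This excludes finitely many $x\ne0$. Write $\Omega=\LL/\varpi$, and write $\one$ for the specialization $h=\gamma-1$. Each $R$ is a discrete valuation ring. Let $\pi$ be a uniformizer, $v_R$ the valuation, and $R_j=R/\pi^j$. For an element of a free $R$-module, $\ind_R$ is the exponent of the largest power of $\pi$ dividing it.

On $\TT\otimes R$ we impose the following conditions: $\cH^\bullet/h$ at $p$; the image of $H^1(L_\ell,\TT)=H^1(L_\ell,T)\otimes\LL$ at $\ell\mid N^-$; the whole finite group $H^1(L_\ell,\TT\otimes R)$ at $\ell\mid N^+$; and the unramified condition elsewhere. These are saturated and self-dual. Propagating them to $\TT\otimes R_j$ and to $W_R=\TT\otimes\mathrm{Frac}(R)/R$, we obtain groups $\Sel(R)$, $\Sel(R_j)$ and $\Sel(W_R)$. The conditions over $R_j$ are Lagrangian, and $\Sel(R_j)=\Sel(W_R)[\pi^j]$ by (T1) (cf.\ \cite[Lemmas 3.5.4 and 3.7.1]{MR}). Put
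\[t(R)=\sum_{\ell\mid N^+}\len H^2(L_\ell,\TT)[h],\qquad t_\ell=\len H^1_{\mathrm{ur}}(\QQ_\ell,W).\]

\begin{lemma}\label{l:t}
\begin{itemize}
\item[i)] $t(R)$ is bounded as $R$ varies, and $t(\one)=2\sum_{\ell\mid N^+}t_\ell$ for every datum.
\item[ii)] For a given datum, $t(\Omega)$ depends only on $\Tb$ and the Euler factors at the primes of $N^+$.
\item[iii)] At $\ell\mid N^+$, the condition over $R_1$ is the Kummer condition if $R=\one$, and the unramified condition if $R=\Omega$.
\end{itemize}
\end{lemma}
\begin{proof}
The group $H^2(L_\ell,\TT)[h]$ lies in the maximal finite submodule. For $h=\gamma-1$ it is dual to $H^1_{\mathrm{ur}}(L_\ell,W)$. For $h=\varpi$ its length is $\len H^2(L_\ell,\TT/\varpi)-\mathrm{rank}_\cO H^2(L_\ell,\TT)$. This rank counts, for each prime of $L_\infty$ above $\ell$, the Frobenius eigenvalues on $T^{I_\ell}$ congruent to $1$. Finally, Frobenius has no invariants on $H^1(I_\ell,\Tb)\otimes\Omega$, and reduction is surjective on unramified classes.
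\end{proof}

\subsection{Control}
\begin{proposition}\label{p:control}
Let $R=\LL/(h)$ be a specialization, and $\Sh_R$ the quotient of $\Sel(W_R)$ by its divisible part.
\begin{itemize}
\item[i)] If $\Sel(W_R)$ is finite, then $\cX$ is torsion and $v_R(\Char\cX)=\len\Sh_R+t(R)$.
\item[ii)] Suppose that $\Sel(W_R)$ has corank one and that $\kappa\in\fS$ is non-zero in $\Sel(R)$. Then $\fS$ and $\cX$ have rank one, and
\[2v_R(\Char\fS/\LL\kappa)-v_R(\Char\cX_\tor)=2\ind_R\kappa-\len\Sh_R-t(R),\]
all terms being finite.
\end{itemize}
\end{proposition}
\begin{proof}
Let $C$ be the Selmer complex of $\TT$ with local conditions $\cH^\bullet[-1]$ at $p$ and $H^1(L_\ell,\TT)[-1]$ at $\ell\mid N$. By duality \cite[Theorem 6.3.4]{Ne1}, its cohomology is $\fS$ in degree one and $\cX$ in degree two. The group $\Sel'=H^1(C\otimes^{\mathbf L}R)$ consists of the classes which lift locally to the $\LL$-adic conditions. Base change and Poitou--Tate duality give exact sequences
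\begin{gather}
0\to\fS/h\to\Sel'\to\cX[h]\to0,\label{e:c1}\\
0\to\Sel'\to\Sel(R)\to\bigoplus_{\ell\mid N^+}H^2(L_\ell,\TT)[h]\to\cX/h\to\Sel(W_R)^\vee\to0.\label{e:c2}
\end{gather}
In case (i), $\Sel(R)=0$. So $\cX[h]=0$ and $v_R(\Char\cX)=\len\cX/h=\len\Sh_R+t(R)$.

Consider (ii). By left exactness and self-duality, $\Hom_\LL(\cX,M)$ is the group of classes with coefficients in $\TT\otimes M$ which pair trivially with the $\LL$-adic local conditions. In particular $\Hom(\cX,\LL)=\fS$ and $\Hom(\cX,R)=\Sel(R)$, compatibly with reduction. As $\cX/h$ has rank one and $\kappa\neq0$, the module $\cX$ has rank one and $\fS$ is free of rank one.

A generator of $\fS$ maps $\cX$ onto an ideal $I$ of finite colength, with kernel $\cX_\tor$. Its index in $\Sel(R)$ is $i=\len\LL/(I,h)$. Hence $\ind_R\kappa=v_R(\Char\fS/\LL\kappa)+i$. Put $i'=\len\Sel(R)/\Sel'$. Then $i=i'+\len\cX[h]$ by \eqref{e:c1}.

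By \eqref{e:c2}, the torsion of $\cX/h$ has length $\len\Sh_R+t(R)-i'$. It is also an extension of $(I/h)_\tor\cong(\LL/I)[h]$, of length $i$, by $\cX_\tor/h$, of length $v_R(\Char\cX_\tor)+\len\cX[h]$. Therefore $v_R(\Char\cX_\tor)=\len\Sh_R+t(R)-2i$.
\end{proof}

\section{Shimura curves, Shimura sets, and level raising}\label{s:shim}

\subsection{Setting}
A prime $q\nmid6pND_K\ell_0$ is \emph{$n$-admissible} if its Frobenius in $E_n=KK'(T_n)$ is conjugate to $\tau$. Then $q$ is inert in $K$ and $K'$, and $q+1\equiv a_q(f)\equiv0\bmod\varpi^n$. We fix a place above $q$ with Frobenius $\tau$, and write $T_n^\pm$ for the eigenspaces. Each admissible prime comes with a sign $\epsilon=\epsilon_q$, which we are free to choose.

The group $G_{L_q}$ acts trivially on $\TT/\varpi^n$. The \emph{toric condition} at $q$ is the cohomology of $T_n^{-\epsilon}\otimes\LL$. It is Lagrangian, as is the unramified condition. Modulo their intersection, both are free of rank one, via maps
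\[v_q:H^1_{\mathrm{ur}}(L_q,\TT/\varpi^n)\to\LL/\varpi^n,\qquad \partial_q:H^1(L_q,T_n^{-\epsilon}\otimes\LL)\to\LL/\varpi^n .\]
Here $v_q$ is evaluation at Frobenius followed by projection to $T_n^\epsilon$, and $\partial_q$ is restriction to inertia.

Let $S$ be a finite set of $n$-admissible primes, identified with their product. Let $X_S$ be the Shimura curve or Shimura set of discriminant $N^-S$ and Eichler level $N^+$. We call $S$ indefinite or definite accordingly. Let $J_S$ be the Jacobian in the first case. For $q\mid S$, let $w_q$ be right translation by a uniformizer of the quaternion algebra at $q$.

An \emph{eigenform of level $S$ modulo $\varpi^n$} is a surjection
\[\varphi:\cO[X_S]\to\cO/\varpi^n\qquad\text{or}\qquad\varphi:T_pJ_S\otimes_{\ZZ_p}\cO\to T_n,\]
Galois equivariant in the second case, with $\varphi T_\ell=a_\ell(f)\varphi$ for $\ell\nmid NS$ and $\varphi w_q=\epsilon_q\varphi$ for $q\mid S$. For $S=1$ and $n=\infty$ there is one, unique up to a unit, by the Jacquet--Langlands correspondence and (T1).

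For a point $P$ of a Shimura curve, $\varphi(P)$ denotes the image of the Kummer class of $(T_\ell-\ell-1)P$, divided by $a_\ell(f)-\ell-1$. Here $\ell$ is any good prime for which the latter is a unit.

\subsection{CM points and reciprocity laws}
Fix a datum. A \emph{CM tower} on $X_S$ is a sequence of CM points $P_s$ of conductor $cp^s$ which follows a path in the tree at $p$. Let $\cG=\Gal(L[cp^\infty]/L)$, where $L[\,\cdot\,]$ denotes a ring class field, and let $\Delta$ be the finite kernel of $\cG\to\Gamma$. In the indefinite case put
\[x_m(S)=\sum_{\delta\in\Delta}\chi(\delta)\varphi(\delta P_{m+1}).\]
In the definite case, let $x_m(S)$ be the group ring element whose coefficient at $\sigma^{-1}$ is $\sum_{\delta}\chi(\sigma\delta)\varphi(\sigma\delta P_{m+1})$.

For $L=K$ the Hecke relation at $p$ shows that these form a system. We write $\kappa^\bullet(S)$ or $\theta^\bullet(S)$ for its signed components, and omit $S$ when $S=1$ and $n=\infty$. For $L=K'$ the three-term relation in \eqref{e:sys} holds for large $m$.

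Suppose that $S$ is indefinite. The classes are unramified outside $pNcS$, and finite at $p$ by \cite{Ray}. They are toric at each $q\mid S$. Indeed, let $Z$ be the character group of the totally toric reduction of $J_S$ at $q$. Then $J_S(L_q)=\Hom(Z,L_q^\times)/Z$, so Kummer classes come from $\Hom(Z,\ZZ_p(1))$. Frobenius acts on this submodule as $qw_q$, so $\varphi$ maps it into $T_n^{-\epsilon}$.

\begin{proposition}\label{p:rec}
Suppose given an eigenform of level $S$ modulo $\varpi^n$ with a CM tower, and an $n$-admissible $q\nmid S$ with either sign. Then there is an eigenform of level $Sq$ with a CM tower such that, up to a unit independent of $m$,
\[v_q\,x_m(S)=x_m(Sq)\quad(S\text{ indefinite}),\qquad \partial_q\,x_m(Sq)=x_m(S)\quad(S\text{ definite}).\]
\end{proposition}
\begin{proof}
We use the geometry described in \cite[\S\S5, 8, 9]{BD} and \cite{Ri}. It requires no hypothesis on $\Tb$ beyond irreducibility.

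Let $S$ be indefinite. The supersingular points of $X_S$ modulo $q$ are defined over $\FF_{q^2}$. They form the Hecke set $X_{Sq}$, with Frobenius acting as $w_q$, and CM towers reduce $\cG$-equivariantly to CM towers. By Ihara's lemma (cf.\ \cite{DT}), the map $\ZZ[X_{Sq}]^0\to J_S(\FF_{q^2})$ has Eisenstein cokernel. Compose it with the surjection
\[J_S(\FF_{q^2})\otimes\cO=H^1(\FF_{q^2},T_pJ_S\otimes\cO)\xrightarrow{\ \varphi\ }T_n\to T_n^\epsilon.\]
This is the required eigenform.

Let $S$ be definite. By the Cerednik--Drinfeld theorem, the dual graph of $X_{Sq}$ at $q$ has vertex set $X_S\times\{0,1\}$, and $w_q$ exchanges the two copies. The edge lengths are prime to $p$. So the $p$-part of the component group $Z^\vee/Z$ is the group of divisors of degree zero on the vertices, modulo the elements $(q+1)(x,i)-(T_qx,1-i)$. Some CM tower on $X_{Sq}$ specializes to the given tower in one copy.

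The map $(x,i)\mapsto\epsilon^i\varphi(x)$ kills these relations, and gives a Hecke-equivariant surjection $Z^\vee\otimes\cO\to\cO/\varpi^n$. Now localize at the eigenvalues of $f$ and at $w_q=\epsilon$. Let $\mathbf T$ be the local algebra generated by the $T_\ell$ with $\ell\nmid pNSq$, and $\rho$ its two-dimensional Galois representation \cite{Ca}. The group algebra acts on the localized Tate module through $M_2(\mathbf T)$, so this module is $\rho\otimes_{\mathbf T}M$ for some $M$.

As $q\not\equiv1\bmod p$, the toric part $Z^\vee(1)$ is the $\epsilon q$-eigenspace of Frobenius, hence isomorphic to $M$. We obtain $M\to\cO/\varpi^n$, and then $\rho\otimes M\to\rho\otimes\cO/\varpi^n\cong T_n$. The restriction to inertia of the Kummer class of a point is given by its image in $Z^\vee/Z$. This proves the second formula.
\end{proof}

From now on, $x_m(S)$ refers to the eigenform obtained from $f$ by adding the primes of $S$ one at a time.

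\subsection{Non-vanishing}
We follow the argument of Vatsal \cite{Va}.

\begin{proposition}\label{p:nv}
For every datum and every $S$, we have $x_m(S)\not\equiv0\bmod\varpi$ for all large $m$. In particular $\kappa^\bullet(S)$ and $\theta^\bullet(S)$ are non-zero modulo $\varpi$.
\end{proposition}
\begin{proof}
By Proposition \ref{p:rec} we may assume that $S$ is definite, with quaternion algebra $B$, and that $n=1$. The elements of $\Delta$ represented by ideles trivial at $p$ form the subgroup
\[\Delta_1=\prod_{\ell\mid cD_L}\bigl(L_\ell^\times/\QQ_\ell^\times(\ZZ_\ell+c\,\cO_{L,\ell})^\times\bigr)_\tor .\]
Summing over $\Delta_1$ replaces $\varphi$ by $\varphi_1=\prod_\ell e_\ell\varphi$, where $e_\ell$ is a combination of right translations at $\ell$. By strong approximation and (T1), no non-zero combination of translates of $\varphi$ is fixed by $\mathrm{SL}_2(\QQ_\ell)$. We check that $e_\ell\varphi'\ne0$ whenever such a combination $\varphi'\neq0$ is a spherical eigenvector at $\ell$.
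\begin{itemize}
\item If $\ell\mid D_L$, then $e_\ell=1\pm\pi_\ell$ for a uniformizer $\pi_\ell$ of $L_\ell$. Vanishing would make $\varphi'$ invariant under two adjacent maximal compact subgroups, hence under $\mathrm{SL}_2(\QQ_\ell)$.
\item If $\ell=\ell_0=c$, then $e_\ell$ is a non-zero combination of degree zero of the $\ell+1$ neighbouring vertices. Such combinations form the Steinberg representation of $\mathrm{GL}_2(\FF_\ell)$, which is irreducible because $p\nmid\ell+1$. Vanishing would make all neighbouring translates equal, hence fixed by $\mathrm{SL}_2(\QQ_\ell)$.
\item If $\ell^r\Vert c$ and $\ell$ splits, then $e_\ell=\sum_{b\bmod\ell^r}\chi_\ell(b)\left(\begin{smallmatrix}1&b/\ell^r\\0&1\end{smallmatrix}\right)$. The representation generated by $\varphi'$ has a non-zero Whittaker functional over $\overline\FF$, as otherwise unipotent elements would act trivially. By the Hecke recursion, the functional is non-zero on $\varphi'$. The operator $e_\ell$ multiplies this value by a Gauss sum.
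\end{itemize}
Thus $\varphi_1\ne0$, and it does not factor through the reduced norm. It is equivariant under a compact subgroup whose norms fill $\widehat\ZZ^\times$, so it is non-constant on every fibre of the norm.

Let $U$ be a level of $\varphi_1$, and let $\delta_1,\dots,\delta_r$ represent $\Delta/\Delta_1$. By Cornut and Vatsal \cite[Corollary 2.10]{CV}, for large $s$ the Galois orbit of $(\delta_iP_s)_i$ in $(B^\times\backslash\widehat B^\times/U)^r$ is a union of fibres of the norm. So it contains two tuples which differ in just one coordinate, where $\varphi_1$ takes different values. For one of them the $\chi$-weighted sum is non-zero.
\end{proof}

\subsection{Level raising and rank lowering}
The first lemma is \cite[Proposition 2.2.9]{How} in our setting.

\begin{lemma}\label{l:flip}
Suppose that two Lagrangian Selmer structures over $R_j$ differ at one prime, where each condition is free of rank one modulo the intersection. Then the images of the two Selmer groups in these quotients are $\pi^bR_j$ and $\pi^{j-b}R_j$ for some $b$.
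\end{lemma}
\begin{proof}
Impose the sum of the two conditions. By Poitou--Tate duality, the image of the resulting Selmer group in $R_j^2$ is Lagrangian for the form $xy$, so it has length $j$. Let its projections be $\pi^bR_j$ and $\pi^{b'}R_j$. A group is not the union of two proper subgroups, so some element generates both projections. Hence $b+b'\ge j$. Comparing lengths, the image is the product of its projections and $b+b'=j$.
\end{proof}

Let $\xi$ be a cocycle of $G_\QQ$ with values in a finite module $M$ on which $G_{E_n}$ acts trivially, and let $\sigma\in G_{E_n}$. By Chebotarev's theorem, infinitely many $n$-admissible $q$ have Frobenius $\tau\sigma$ in any given finite extension. For these, $\res_q\xi$ is the projection of $\xi(\sigma)$ to $M^{\tau=1}$.

The element $\zeta$ of (T2) is central in $\Gal(E_n/\QQ)$. So restriction to $E_n$ is injective on $H^1(\QQ,M)$ whenever $\zeta-1$ is invertible on $M$. Let $\psi$ denote a character of $\Gal(KK'/\QQ)$. The values on $G_{E_n}$ of a non-zero class in $H^1(\QQ,\Tb\otimes\psi)$ then span $\Tb$. A group is not covered by four subgroups of index at least $p$, so we obtain:
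\begin{itemize}
\item[(C1)] Given at most four non-zero classes in groups $H^1(\QQ,\Tb\otimes\psi)$, some $\sigma$ makes all of them non-zero at $q$.
\end{itemize}
Applying this to an eigencomponent of the socle, with $\epsilon_q=\psi(\tau)$, gives:
\begin{itemize}
\item[(C2)] For $x\in H^1(K,\TT\otimes R_j)$ and large $n$, there are infinitely many $n$-admissible $q$ with $v_q$ injective on $R_jx$.
\end{itemize}
Here it suffices that $\varpi^n$ kills $R_j$.

For each of the four $\psi$ we consider two structures on $\Tb\otimes\psi$ over $\QQ$, away from $p$. Both are toric at $S$, Kummer at $N^-$, and unramified outside $NS$. At the primes dividing $N^+$, one is Kummer and the other is unramified. At $p$, the plane $H^1(\QQ_p,\Tb\otimes\psi)$ has two isotropic lines, one of which is the finite line.

Call $S$ \emph{good} if it is non-empty and indefinite, and if each of the eight structures has trivial Selmer group for some isotropic line at $p$.

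\begin{proposition}\label{p:lift}
For arbitrarily large $n$ there are a good set $S$ of $n$-admissible primes and a newform $g\in S_2(\Gamma_0(NS))$ with eigenvalues in $\cO$ such that:
\begin{itemize}
\item[a)] Every eigenform of level $S$ modulo $\varpi^n$ is congruent modulo $\varpi$ to a surjection $\varphi_g:T_pJ_S\otimes\cO\to T_g$.
\item[b)] At $\ell\mid N$, the forms $f$ and $g$ have the same Euler factors and define the same Kummer conditions on each $\Tb\otimes\psi$. At $q\mid S$ the Kummer condition of $g$ is the toric condition.
\end{itemize}
\end{proposition}
\begin{proof}
All constants in this proof are independent of $n$.

\emph{Step 1: good sets of bounded size.} Start with an indefinite set of one or two primes. By Lemma \ref{l:flip}, we may choose the lines at $p$ so that all eight Selmer groups have even dimension. These dimensions are bounded.

A new prime $q$ of sign $\epsilon$ changes only the four structures with $\psi(\tau)=\epsilon$. By Lemma \ref{l:flip}, it lowers a dimension by one if some class is non-zero at $q$, and raises it by one otherwise. Add two primes of sign $\epsilon$ in turn, each chosen by (C1) to detect a class in every non-zero group of that sign. Each of the four dimensions $d$ becomes $\max(d-2,0)$. Repeating this gives a good set of bounded size.

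\emph{Step 2: adjoint Selmer groups.} Put $D=\mathrm{ad}^0T$ and $D_j=D/\varpi^j$. Let $e_\epsilon\in D$ generate $\Hom(T^\epsilon,T^{-\epsilon})$. The submodule $\cO[G_\QQ]e_\epsilon$ has finite index in $D$. If $f$ has no CM, this holds because $D[1/p]$ is irreducible. If $f$ has CM, then $D[1/p]$ is the sum of two irreducible pieces, diagonal and antidiagonal in a basis exchanged by $\tau$, and $e_\epsilon$ has a non-zero component in each.

For $j\le n$, define $\Ad_j(S)\subset H^1(\QQ,D_j)$ by the image of $H^1_{\mathrm f}(\QQ_\ell,D)$ at $\ell\nmid S$, and by $H^1(\QQ_q,(\cO/\varpi^j)e_{\epsilon_q})$ at $q\mid S$. The latter is free of rank one and injects under restriction to inertia. Let $\Ad_j^*(S)\subset H^1(\QQ,D_j(1))$ be the dual Selmer group.

For $\ell\mid N$ the group $H^2(\QQ_\ell,D)$ is finite, by purity. So in the Greenberg--Wiles formula $p$ contributes $j$, infinity contributes $-j$, and the other places contribute zero. Moreover $\Ad_j=\Ad_n[\varpi^j]$, and likewise for $\Ad^*$. Hence $\Ad_j(S)\cong\Ad^*_j(S)$ as $\cO$-modules.

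By \cite{DFG}, $H^1_{\mathrm f}(\QQ,D[1/p])=0$ if $p\nmid2N$ and $\Tb$ is absolutely irreducible over the quadratic subfield of $\QQ(\mu_p)$. This holds here, because the ratio of the fundamental characters has order $p+1>2$. So $\len\Ad_j(1)\le C_0$ for all $j$.

We claim that there is a constant $C_1$ with the following properties, for $j>C_0$.
\begin{itemize}
\item If $\xi\in\Ad_j(S)$ has order $\varpi^j$, then some $\sigma\in G_{E_n}$ gives $\res_q\xi$ of valuation at most $C_1$.
\item If $\xi^*\in\Ad_j^*(S)$ has order $\varpi^j$, then some $\sigma$ gives $\res_q\xi^*$ whose pairing with the generator of the new condition at $q$ has valuation at most $C_1$.
\end{itemize}
Indeed, $\varpi^{j-C_0-1}\xi\notin\Ad_j(1)$, so this class ramifies at a prime of $S$. Hence the span of the $G_\QQ$-stable group $\xi(G_{E_n})$ contains $\varpi^{C_0}\cO[G_\QQ]e_\epsilon$ for some $\epsilon$. This gives the first property. For the second, restriction to $E_n$ is injective, so $\xi^*(G_{E_n})$ contains a primitive vector. One of its conjugates pairs with $e_\epsilon$ to an element of bounded valuation.

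As $p\ge5$, the element $\zeta$ acts on $D$, $T$ and $D(1)$ by three scalars which are distinct modulo $p$. So the values at $\sigma$ of cocycles of these three kinds can be prescribed independently.

\emph{Step 3: bounding $\Ad_n(S)$.} Suppose that for every $n$ there is a good $S$ with $\len\Ad_i(S)\le ri+C$ for all $i\le n$. By Step 1 this holds for some $r$ and $C$. If $r\ge1$, we show that it holds for $r-1$ and a new constant.

Fix $j>C+C_0+3C_1$ and let $n\geq j$. It suffices to find a good $S'$ such that $\Ad_j(S')$ has length at most $rj+C$ and fewer than $r$ cyclic factors of length $j$. For then $\len\Ad_i(S')\le(r-1)i+rj+C$. If $S'=S$ does not work, then $\Ad_j(S)$ and $\Ad_j^*(S)$ contain classes of order $\varpi^j$.

Add a prime $q$ of sign $+$ which detects such a dual class as in Step 2, and at which all of $\Ad_j(S)$ vanishes. Then $\Ad_j(S)\subset\Ad_j(Sq)$. By global reciprocity the quotient has length at most $C_1$.

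Next add a prime $q'$ of sign $+$ which detects classes of order $\varpi^j$ in both $\Ad_j(Sq)$ and $\Ad_j^*(Sq)$. Choose it also to detect the four one-dimensional Selmer groups created by $q$. Then $S'=Sqq'$ is good. By reciprocity, the image of $\Ad_j(S')$ at $q'$ has length at most $C_1$. The kernel has colength at least $j-C_1$ in $\Ad_j(Sq)$. Therefore
\[\len\Ad_j(S')\le rj+C+3C_1-j<rj,\]
as required. By induction we obtain good sets with $\len\Ad_n(S)$ bounded.

\emph{Step 4: the newform.} For such an $S$, localize $T_pJ_S\otimes\cO$ at the eigenvalues of $f$ and the signs $\epsilon_q$. Let $\mathbf T$ be the reduced algebra generated by the $T_\ell$ with $\ell\nmid pNS$. Proposition \ref{p:rec} gives a homomorphism $\lambda:\mathbf T\to\cO/\varpi^n$.

A derivation $\mathbf T\to\cO/\varpi^n$ along $\lambda$ gives a first order deformation of $T_n$, and is determined by it. The deformation has cyclotomic determinant, is flat at $p$, and is of Steinberg type with sign $\epsilon_q$ at $q\mid S$. The flat classes form the image of $H^1_{\mathrm f}(\QQ_p,D)$ by Fontaine--Laffaille theory (cf.\ \cite{DFG}). The conditions at $\ell\mid N$ have bounded index. So the module of derivations has length at most a constant $C$.

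Write $\mathbf T=\cO[[z_1,\dots,z_r]]/I$ with $\lambda(z_i)=0$, and let $n>2C$. There are $F_1,\dots,F_r\in I$ whose Jacobian determinant at $0$ has valuation at most $C$. By Hensel's lemma they have a common zero $y\equiv0\bmod\varpi^{n-C}$. Write $F_i=\sum_l b_{il}(z_l-y_l)$ and $e=\det(b_{il})$. Then $e(z_l-y_l)=0$ in $\mathbf T$, and $\lambda(e)$ has valuation at most $C$. So $e\mathbf T=\cO e$ is non-zero and torsion-free. The action on it defines a homomorphism $\mathbf T\to\cO$ congruent to $\lambda$ modulo $\varpi^{n-C}$.

This gives a newform $g$ of level dividing $NS$ and divisible by $N^-S$. By \cite{Ca}, $T_g\cong T$ modulo $\varpi^{n-C}$. Let $n$ be large and $\ell\mid N$. The Swan conductors agree and $\mathrm{rank}\,T_g^{I_\ell}\le\mathrm{rank}\,T^{I_\ell}$, so $g$ has level exactly $NS$. Thus $e$ is a multiple of the projector onto a single copy of $T_g[1/p]$, and kills $\ker\varphi_g$. Hence $\varpi^C\varphi(\ker\varphi_g)=0$ for every eigenform $\varphi$ of level $S$. This proves (a).

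If $\ell^2\mid N$, both Euler factors are trivial. If $\ell\Vert N$, the sign $a_\ell$ is determined by the action of Frobenius on the image of monodromy in $T_{n-C}$. For large $n$, the image of $H^1(\QQ_\ell,T_{n-C}\otimes\psi)$ modulo $\varpi$ is the Kummer condition of $f$, and it contains that of $g$. At $q\mid S$ the Kummer condition of $g$ lies in the toric one. All these conditions are Lagrangian, so the inclusions are equalities.
\end{proof}

\section{Signed bipartite Euler systems}\label{s:bip}

In this section $L=K$ and $\chi\in\{1,\eta'\}$. We fix $\bullet\in\{\flat,\sharp\}$ and omit it.

\subsection{An invariant of level raising}
Let $R$ be a specialization. Define $\Sel_j(S)$ by replacing the conditions of $\Sel(R_j)$ at $S$ by the toric ones. We still have $\Sel_j(S)[\pi^i]=\Sel_i(S)$ for $i\le j$.

\begin{lemma}\label{l:in}
For large $n$ and every indefinite set $S$ of $n$-admissible primes, $\kappa(S)$ maps into $\Sel_j(S)$. If $R=\Omega$, the bound on $n$ is independent of $j$.
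\end{lemma}
\begin{proof}
The toric conditions pass from $x_m(S)$ to $\kappa(S)$ by the uniqueness in Lemma \ref{l:dec}. At $p$ use Theorem \ref{t:local}(iii), or (ii) if $R=\Omega$. At $\ell\mid N$, the images of $H^1(K_\ell,\TT/\varpi^n)$ in the finite group $H^1(K_\ell,\TT\otimes R_j)$ stabilize to the image of $H^1(K_\ell,\TT)$.

For $R=\Omega$ there is no condition on $\TT\otimes\Omega$ at $N^+$. At $\ell\mid N^-$ it suffices that the image of $H^1(K_\ell,T_n)$ in $H^1(K_\ell,\Tb)$ has stabilized.
\end{proof}

We take $n$ as in this lemma.

\begin{lemma}\label{l:inv}
Let $S$ be definite and $S'$ indefinite, one obtained from the other by adding a prime $q$. Suppose that $\theta(S)$ has valuation $e<j/2$ in $R_j$. Then $\pi^e\Sel_j(S)=0$, and $\Sel_j(S')\cong R_j\oplus M$ with $\pi^eM=0$.

Put $i=j-\len R_j\kappa(S')$, and let $b$ be the length of the image of $\Sel_j(S)$ under $v_q$ or $\partial_q$. Then $e=i+b$ and
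\begin{equation}\label{e:d}
2e-\len\Sel_j(S)=2i-\len M.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{l:flip}, the image of $\Sel_j(S')$ is $\pi^bR_j$. It contains $\theta(S)$ by Proposition \ref{p:rec}, so $b\le e$. The same inequality holds for any new prime added to $S$. With (C2) this gives $\pi^e\Sel_j(S)=0$.

The two maps at $q$ have the same kernel. Hence $\pi^e\Sel_j(S')$ is cyclic, and
\[\len\Sel_j(S')=\len\Sel_j(S)+j-2b.\]
Subtract the corresponding formula for $j-1$. It follows that $\Sel_j(S')$ has an odd number of cyclic factors of length $j$. So $\Sel_j(S')=R_js\oplus M$ with $R_js$ free and $\pi^eM=0$, and $\len\Sel_j(S)=\len M+2b$.

The image of $M$ at $q$ lies in $\pi^{j-e}R_j$, and $j-e>e\ge b$. So the image of $s$ has valuation $b$. The coefficient of $s$ in $\kappa(S')$ therefore has valuation $e-b$, and this valuation is $i$.
\end{proof}

\subsection{One divisibility}
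For a specialization $R$ in which $\theta$ or $\kappa$ is non-zero, put
\[d(R)=2v_R(\theta)-\len\Sh_R\qquad\text{or}\qquad d(R)=2\ind_R\kappa-\len\Sh_R .\]

\begin{theorem}\label{t:div}
The modules $\fS$ and $\cX$ have the ranks stated in Theorem \ref{t:main}, and the ideals appearing there have $\mu$-invariant zero. The quotient
\[\delta_f=\theta^2/\Char\cX\qquad\text{or}\qquad\delta_f=\Char(\fS/\LL\kappa)^2/\Char\cX_\tor\]
lies in $\LL$. For every $R$ as above, $\Sel(W_R)$ has corank zero or one respectively, and
\begin{equation}\label{e:delta}
v_R(\delta_f)=d(R)-t(R).
\end{equation}
\end{theorem}
\begin{proof}
Take $j$ large. In the definite case, Lemma \ref{l:inv} applies with $S=1$. In the indefinite case, (C2) gives $q$ such that $\theta(q)$ has valuation $\ind_R\kappa$, so it applies with $S'=1$. This gives the coranks, and shows that \eqref{e:d} equals $d(R)$ at level $1$. Proposition \ref{p:control} now gives \eqref{e:delta}. By Proposition \ref{p:nv} we may take $R=\Omega$, which proves the assertions on ranks and $\mu$-invariants.

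We claim that $d(R)\ge0$. Let $S$ be definite, with $e<j/2$ and $\Sel_j(S)\ne0$. By (C2), add $q$ with $b>0$, and then $q'$ with $v_{q'}$ injective on $R_j\kappa(Sq)$. Then $\theta(Sqq')$ has valuation $i=e-b<e$, and \eqref{e:d} is unchanged. After finitely many steps $\Sel_j(S)=0$, and then \eqref{e:d} is non-negative.

Enlarge $\cO$ so that the distinguished polynomials occurring in $\delta_f$ split. By \eqref{e:delta} and Lemma \ref{l:t}(i), the valuation of $\delta_f$ at $\gamma=1+x$ is bounded below for all but finitely many $x\in\varpi\cO$. So $\delta_f$ has no pole. As its $\mu$-invariant is zero, it lies in $\LL$.
\end{proof}

\begin{proposition}\label{p:transfer}
Let $\chi=1$, and let $g$ be given by Proposition \ref{p:lift} for large $n$. Then $\lambda(\delta_f)=\lambda(\delta_g)$.
\end{proposition}
\begin{proof}
Take $R=\Omega$, so that $v_R$ is the $\lambda$-invariant. Pass from level $1$ to level $S$ one prime at a time. By Proposition \ref{p:nv}, the theta elements along the way are non-zero in $\Omega$. So Lemma \ref{l:inv} applies at every step once $j$ is large.

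By Proposition \ref{p:lift} and Theorem \ref{t:local}(ii), $\Sel_j(S)$ and $\kappa(S)\bmod\varpi$ are the Selmer group and the Heegner class of $g$. So $d(\Omega)$ is the same for $f$ and $g$. The same holds for $t(\Omega)$ by Lemma \ref{l:t}(ii). Now apply \eqref{e:delta}.
\end{proof}

\section{The auxiliary split field}\label{s:split}

\subsection{Setting}
Fix $g$ as in Proposition \ref{p:transfer}. From now on $A$, $T$, $G$, $a$ and the Selmer groups refer to $g$, whose level has inert part $N^-S$. Let $\varphi:J_S\to A$ induce $\varphi_g$. For each datum put
\[y_{L,\chi}=\sum_{\sigma\in\Gal(L[c]/L)}\chi(\sigma)\varphi(\sigma P_0)\in A(KK')\otimes\cO .\]
Write $\ind y$ for the index of $\varpi$-divisibility, and $t=t(\one)$. By Lemma \ref{l:t}(i), $t$ is the same for all four data.

\begin{lemma}\label{l:small}
The following hold with either the Kummer or the unramified conditions at $N^+$.
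\begin{itemize}
\item[i)] The Selmer group of $\Tb$ over $K$ with the finite condition at $p$ is one-dimensional, and $\res_p$ is injective on it.
\item[ii)] For $\chi\in\{1,\eta\}$, the Selmer group of $\Tb\otimes\chi$ over $K'$ with the trivial condition at one prime above $p$ and no condition at the other is zero.
\end{itemize}
\end{lemma}
\begin{proof}
Since $S$ is good, the Selmer group of $\Tb\otimes\psi$ over $\QQ$ with no condition at $p$ maps isomorphically onto an isotropic line in $H^1(\QQ_p,\Tb\otimes\psi)$. Let $s_\psi\in\{0,1\}$ be the dimension with the finite condition. Then $s_\psi=1$ exactly when this line is the finite line.

All four data have root number $-1$. For the Kummer conditions, the parity theorem \cite{Ne2} and the Cassels--Tate pairing therefore show that $s_1+s_\eta$, $s_1+s_{\eta'}$ and $s_\eta+s_{\eta\eta'}$ are odd. Passing to the unramified conditions changes all four parities equally, by Lemma \ref{l:flip}, because every $\psi$ is trivial at $N^+$. This proves (i).

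For (ii), $\eta'$ is trivial at $p$, and the lines for $\chi$ and $\chi\eta'$ are distinct. So the sum of the two groups injects at each prime of $K'$ above $p$.
\end{proof}

\subsection{The $p$-adic $L$-function}
Let $L=K'$ and $\chi\in\{1,\eta\}$, and fix a prime $\mathfrak p$ above $p$. We recall the construction of Bertolini--Darmon--Prasanna and Brooks \cite{BDP,Br}, in the form of \cite[\S3]{CH} and \cite[\S4]{BCK}.

Let $P=\breve\ZZ_p[[z-1]]$, with the Frobenius lift $\phi:z\mapsto z^p$. Frobenius on the special fibre of $G$ satisfies $F^2-aF+p=0$. So Honda's theory \cite{Ho} shows that
\[\mathcal E=\Bigl(1-\frac ap\phi+\frac1p\phi^2\Bigr)\circ\log:\ G(P)\longrightarrow\cO\otimes P\]
is an isomorphism of $\cO$-modules.

The group $\cG$ permutes the conjugates of $P_0$ together with their Serre--Tate coordinates $z$. Restricting $\varphi$ to the disc indexed by $\sigma\in\cG$ gives $\psi_\sigma\in G(P)$. Its value at $z=1$ is $\varphi(\sigma P_0)$. Its value at a suitable primitive $p^s$-th root of unity is $\varphi(\sigma P'_s)$, where $P'_s$ is a conjugate of $P_s$ independent of $\sigma$.

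The series $\mathcal E\psi_\sigma$ is the expansion of the $p$-depleted primitive of the differential attached to $g$. These series are the Amice transforms of the restrictions of a single measure on $\cG$ to the cosets of the inertia group $\ZZ_p^\times$. Multiplying this measure by $\chi$ and pushing it forward to $\Gamma$ defines $\cL\in\LL\widehat\otimes\breve\ZZ_p$.

By Shimura reciprocity, $\Fr$ multiplies $\cL$ by an element of $\pm\Gamma$. So its components in the local factors $\LL^{\mathrm{ur}}$ of this ring have the same $\mu$-invariant. Evaluating at $z=1$ gives $\cL(\one)=p^{-1}(1-\chi(p)a+p)\log y_{K',\chi}$. Since $\log G(\breve\ZZ_p)=p\cO\otimes\breve\ZZ_p$, we have
\begin{equation}\label{e:val}
\ind y_{K',\chi}\le\mathrm{ord}_\varpi\cL(\one).
\end{equation}

Results like the next lemma are due to Hsieh \cite{Hs} and Burungale \cite{Bu}. For our form $g$ there is a direct proof.

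\begin{lemma}\label{l:mu}
We have $\mu(\cL)=0$.
\end{lemma}
\begin{proof}
Otherwise $\mathcal E\bigl(\sum_{\delta\in\Delta}\chi(\delta)\psi_{\sigma\delta}\bigr)\equiv0\bmod\varpi$ for every $\sigma$, so these sums lie in $\varpi G(P)$. Evaluate at roots of unity and use (T1). Each $x_m\bmod\varpi$ is then trivial at all primes above $\mathfrak p$. So these classes lie in $(\cX/\varpi)^\vee$, for the appropriate choice of summand at $p$.

This group is finite, by Lemma \ref{l:small}(ii), Lemma \ref{l:t}(iii) and \eqref{e:c2} with $R=\Omega$. Hence one open subgroup of $\Gamma$ fixes all $x_m\bmod\varpi$. For large $m$ we get $x_{m-1}\equiv-\Tr x_{m+1}\equiv-px_{m+1}\equiv0$, contradicting Proposition \ref{p:nv}.
\end{proof}

\subsection{Eisenstein congruences}
We use the following case of \cite[Theorem 4.41]{FW}. For square-free level, see Castella--Liu--Wan \cite{CLW}.

\begin{theorem}[Fouquet--Wan]\label{t:FW}
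Let $g'\in S_2(\Gamma_0(M))$ be a newform, and $p\nmid 2M$ a prime split in an imaginary quadratic field $K'$. Assume that:
\begin{itemize}
\item the residual representation is absolutely irreducible on $G_{\QQ_p}$;
\item some prime dividing $M$ is non-split in $K'$, and every such prime divides $M$ exactly once;
\item if $2$ is non-split in $K'$, then $2\mid M$.
\end{itemize}
Let $\cX^{\mathrm{Gr}}$ be the dual Selmer group of $g'$ over the $\ZZ_p^2$-extension of $K'$, with no condition at one prime above $p$ and the trivial condition elsewhere. Let $\cL^{\mathrm{Gr}}$ be the corresponding two-variable Rankin--Selberg $p$-adic $L$-function. Then $\cL^{\mathrm{Gr}}$ divides $\Char\cX^{\mathrm{Gr}}$ after inverting the non-zero elements of the cyclotomic Iwasawa algebra.
\end{theorem}

\begin{proposition}\label{p:index}
For $\chi\in\{1,\eta\}$, the point $y_{K',\chi}$ is non-torsion and $2\ind y_{K',\chi}\le t$.
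\end{proposition}
\begin{proof}
Theorem \ref{t:FW} applies to $g'=g\otimes\chi$, by (T1), the choice of $K'$, and the fact that $S$ is non-empty. The operators $e_\ell$ for $\ell\mid c$ in Proposition \ref{p:nv}, followed by multiplication by $\chi$ of the reduced norm, carry the new vector of $g$ to that of $g'$. So $\cL$ is, up to a unit of $\LL^{\mathrm{ur}}[1/p]$, the function of \cite{BDP,Br} attached to $g'$.

The restriction of $\cL^{\mathrm{Gr}}$ to the anticyclotomic line interpolates the same central values as $\cL^2$, and the two agree up to a unit of $\LL^{\mathrm{ur}}[1/p]$ (cf.\ \cite[\S8]{Br}, \cite[\S4]{BCK} and \cite[\S5]{JSW}). Exchanging the primes above $p$ amounts to the involution $\gamma\mapsto\gamma^{-1}$, which does not affect values at $\one$.

Let $\gamma_+$ generate the cyclotomic direction. As $\cL\neq0$, the function $\cL^{\mathrm{Gr}}$ is prime to $\gamma_+-1$. So it divides $H\cdot\mathrm{Fitt}(\cX^{\mathrm{Gr}})$ for some cyclotomic power series $H$ not vanishing at $\gamma_+=1$.

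The modules $\cX^{\mathrm{Gr}}/(\gamma_+-1)$ and $\cX$ agree after inverting $p$. Indeed, the kernels of local restriction vanish at $p$ by (T1), and at the other split primes because the two local towers coincide. At the remaining primes they have bounded exponent. Taking Fitting ideals, $\cL^2$ divides $\Char\cX$ in $\LL^{\mathrm{ur}}[1/p]$. By Lemma \ref{l:mu} it divides it in $\LL^{\mathrm{ur}}$.

By Lemma \ref{l:small}(ii) and Proposition \ref{p:control}(i), $\Char\cX$ has valuation $t$ at $\one$. Now use \eqref{e:val}.
\end{proof}

\subsection{Comparison of Heegner points}
\begin{proposition}\label{p:GZ}
The points $y_{K,1}$ and $y_{K,\eta'}$ are non-torsion, and
\[\ind y_{K,1}+\ind y_{K,\eta'}=\ind y_{K',1}+\ind y_{K',\eta}.\]
\end{proposition}
\begin{proof}
Let $F$ be the Hecke field of $g$, with a real embedding. The four points are defined in $A(KK')\otimes\QQ$, which carries the $F$-bilinear height pairing. For every datum, $N^+$ is split, $N^-S$ is inert, and $c$ is prime to the level. So the explicit Gross--Zagier formula of Cai, Shu and Tian \cite[Theorem 1.5]{CST} applies with the same curve and parametrization. It reads
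\[L'(g/L,\chi,1)=\frac{C_\varphi\,\langle y_{L,\chi},y_{L,\chi}\rangle}{u_{L,c}^2\,c\,\sqrt{|D_L|}},\]
where $u_{L,c}\in\{1,2,3\}$ and $C_\varphi\ne0$ is independent of the datum. Moreover
\[L(g/K,s)\,L(g/K,\eta',s)=\prod_\psi L(g\otimes\psi,s)=L(g/K',s)\,L(g/K',\eta,s),\]
and each of the four outer factors vanishes at $s=1$. Comparing second derivatives gives
\[\langle y_{K,1},y_{K,1}\rangle\langle y_{K,\eta'},y_{K,\eta'}\rangle=\langle y_{K',1},y_{K',1}\rangle\langle y_{K',\eta},y_{K',\eta}\rangle\]
up to a factor in $\ZZ_{(p)}^\times$. The right side is non-zero by Proposition \ref{p:index}.

By Theorem \ref{t:div} with $R=\one$ and $\bullet=\flat$, the Selmer groups of $g$ and $g\otimes\eta'$ over $K$ have corank one. So $A(KK')\otimes\QQ=Fy_{K,1}\oplus Fy_{K,\eta'}$, and the two summands are eigenlines for distinct characters of $\Gal(KK'/\QQ)$. The points $y_{K',1}$ and $y_{K',\eta}$ are non-zero and lie in complementary sums of eigenspaces. Hence, in some order, they equal $\alpha y_{K,1}$ and $\beta y_{K,\eta'}$ with $\alpha,\beta\in F$. The height identity gives $(\alpha\beta)^2\in\ZZ_{(p)}^\times$.
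\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
By Theorem \ref{t:div} and Proposition \ref{p:transfer}, it suffices to show that $\delta_g^\flat$ and $\delta_g^\sharp$ are units for the datum $(K,1)$.

For $\chi\in\{1,\eta'\}$, the specialization of $\kappa^\flat$ at $\one$ is the corestriction of $x_{-1}$, which is a unit multiple of $y_{K,\chi}$. So \eqref{e:delta} gives
\[0\le\mathrm{ord}_\varpi\,\delta^\flat_{g,\chi}(\one)\le2\ind y_{K,\chi}-t .\]
By Propositions \ref{p:GZ} and \ref{p:index}, the sum of the two right sides is at most zero. Hence $\delta_g^\flat$ is a unit.

For the other sign, take $\chi=1$ and $R=\Omega$. By Lemmas \ref{l:small}(i) and \ref{l:t}(iii), the group $\Sel^\flat(R_1)$ is one-dimensional and injects at $p$. So $\Sh_\Omega^\flat=0$, and a generator of $\Sel^\flat(\Omega)$ is indivisible in $\cH/\varpi$. The Heegner system is geometric at $p$, so Theorem \ref{t:local}(iv) gives
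\[d^\sharp(\Omega)\le2\ind_\Omega(\res_p\kappa^\sharp)=2\ind_\Omega(\res_p\kappa^\flat)=d^\flat(\Omega).\]
By \eqref{e:delta}, $\lambda(\delta^\sharp_g)\le\lambda(\delta_g^\flat)=0$. As $\delta_g^\sharp$ lies in $\LL$ and has $\mu$-invariant zero, it is a unit. \qed

\begin{proof}[Proof of Corollary \ref{c:conv}]
We return to $f$, with $\bullet=\flat$ and $R=\one$. By \eqref{e:c2}, $\cX/(\gamma-1)$ has rank one, so $\Char\cX_\tor$ does not vanish at $\one$. By Theorem \ref{t:main} and \eqref{e:c1}, the Heegner point is non-torsion. The Gross--Zagier formula gives $L'(f/K,1)\ne0$, and \eqref{e:delta} gives the index.
\end{proof}

\end{document}
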